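\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbb A}\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}\newcommand{\flb}{{\bar{\mathfrak l}}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\rU}{\mathrm U}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\inv}{inv}

\newtheorem{thm}{Theorem}\numberwithin{thm}{subsection}
\newtheorem{prop}[thm]{Proposition}
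\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainresult}{Main Result}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Non-vanishing for definite unitary groups]{Non-vanishing of anticyclotomic $p$-adic $L$-functions for definite unitary groups of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Greenberg and Rohrlich showed that, in an anticyclotomic family of Hecke characters of an imaginary quadratic field, the central $L$-value vanishes only finitely often unless the root number forces it to. Their methods, and those later developed for $\GL_2$, do not reach $L$-functions of high degree.

We prove the corresponding theorem for every automorphic representation with cuspidal base change on a definite unitary group over $\Q$, of any rank, weight and level. In particular, the standard $p$-adic $L$-function of such a representation is nonzero on each anticyclotomic branch of root number $+1$. The proof changes the prime. A vanishing branch at one split prime forces vanishing for tame twists at all other split primes. We rule this out by deforming a cuspidal theta lift to $\rU(n+1,1)$, which produces Selmer classes, and then choosing a tame twist for which those classes cannot exist.
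\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and context}

\subsubsection{The theorems of Greenberg and Rohrlich}
Let $K$ be an imaginary quadratic field. R.~Greenberg \cite{Gr1,Gr2} and D.~Rohrlich \cite{Ro} proved that an anticyclotomic family of conjugate self-dual Hecke characters of $K$ has only finitely many members with root number $+1$ and vanishing central value. Thus Katz's $p$-adic $L$-function is nonzero on the self-dual branches of sign $+1$. Much of the anticyclotomic Iwasawa theory of CM elliptic curves rests on this fact.

Katz's construction has since been extended to unitary groups. E.~Eischen, J.~Fintzen, E.~Mantovan and I.~Varma \cite{EFMV} supplied the differential operators and families in every signature, and Eischen, M.~Harris, J.-S.~Li and C.~Skinner \cite{EHLS} built the $p$-adic $L$-functions. These constructions leave open whether the resulting function is identically zero on the line of central values. For a form on $\rU(n)$, the question concerns a sequence of $L$-functions of degree $2n$ over $\Q$ whose $k$-th member has analytic conductor about $k^{2n}$.

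\subsubsection{Three approaches and their limits in higher rank}
Earlier non-vanishing theorems rely mainly on the following tools.

\medskip
\noindent{\bf (1) Averages.} Greenberg and Rohrlich evaluate a mean value. Even for the much larger family of all Dirichlet twists, this approach has only recently reached $\GL_4$ \cite{RY}. Using periods instead, D.~Jiang and L.~Zhang \cite{JZ} found one non-vanishing self-dual twist of a form on $\rU(n)$ for $n\le4$, and for $n\geq5$ assuming a conjecture on Arthur packets.

\medskip
\noindent{\bf (2) Serre--Tate expansions.} H.~Hida \cite{Hi}, M.-L.~Hsieh \cite{Hs}, and A.~Burungale and Hida \cite{BH} determine $\mu$-invariants for Hecke characters and for forms on $\GL_2$. Their measures are finite sums of translates of Serre--Tate expansions. In rank $n$ one must also push forward along the determinant, whose fibres have positive dimension.

\medskip
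\noindent{\bf (3) Non-central values.} A $p$-adic $L$-function is nonzero if it interpolates a value away from the center; see \cite{DJR,Ei}. On the anticyclotomic line every interpolated value is central. Accordingly, the anticyclotomic results of D.~Liu \cite{Li} start from the hypothesis that one specialization is nonzero.

\subsection{Main results, new ideas, and relation to earlier work}

\subsubsection{Three main results}
Let $V$ be a positive definite Hermitian space over $K$ of dimension $n\ge1$. Let $\pi$ be an automorphic representation of $G=\rU(V)$ whose base change $\Pi$ to $\GL_n(\bA_K)$ is cuspidal. Let $\eta$ be the quadratic character of $K/\Q$, and let $\mathfrak X$ be the set of Hecke characters of $K$ that restrict to $\eta^n$ on $\bA_\Q^\times$. For $\chi\in\mathfrak X$, the root number of $\Pi\otimes\chi$ is $\pm1$. Its archimedean parameter is $\bigoplus_j(z/\bar z)^{\lambda_j}$, with $\lambda_1>\dots>\lambda_n$ in $\half+\Z$. We call $\chi$ \emph{definite} if all the $\lambda_j$ have the same sign. This excludes finitely many infinity types.

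\begin{mainresult}[Theorem \ref{main}]
Let $D\geq1$, and let $p\ge5$ split in $K$. Only finitely many definite $\chi\in\mathfrak X$ of conductor dividing $Dp^\infty$ satisfy
\[\varepsilon(\half,\Pi\otimes\chi)=1\quad\text{and}\quad L(\half,\Pi\otimes\chi)=0.\]
In particular, only finitely many $\chi\in\mathfrak X$ of bounded conductor do so.
\end{mainresult}

There is no hypothesis on ramification, ordinarity, or the image of Galois. Section \ref{appl} gives consequences for $p$-adic $L$-functions and symmetric powers. The proof combines the next two results.

\begin{mainresult}[summary of Corollary \ref{change}]
Let $\psi$ be the unramified character of $\rU(1)$ defined in Section \ref{twisting}. Suppose that the equal rank theta lift of $\pi\otimes\psi^k$ is locally nonzero but globally zero for all $k\ge0$. Then it remains zero after twisting by any product of the finite order characters obtained by reducing $\psi$ modulo split primes $q\ge5$.
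\end{mainresult}

\begin{mainresult}[summary of Theorems \ref{lower} and \ref{upper}]
Let $\rho$ be the associated $\ell$-adic Galois representation, for a suitable split prime $\ell$. Let $A$ be the first order cyclotomic deformation of the trivial character. Global vanishing of the theta lift forces $\dim\Sel(\rho\otimes A)\ge2$. On the other hand, some twist as in Main Result 2 has $\dim\Sel(\rho\otimes A)\le1$.
\end{mainresult}

\subsubsection{Methods}
The first reduction, from infinitely many zeros to an arithmetic progression of zeros, is Greenberg's. The new point is that the same complex numbers are the moments of a $q$-adic measure for \emph{every} split prime $q\geq 5$. Their vanishing therefore spreads to a family of twists large enough for the Chebotarev density theorem. We build the measures from the integrality of CM theta functions, as developed by K.~Bannai and S.~Kobayashi \cite{BK}. T.~Finis \cite{Fi} used such theta functions to study anticyclotomic Hecke $L$-values. A related construction for Fourier--Jacobi periods has been announced by R.~Beuzart-Plessis and X.~Dimitrakopoulou (see \cite{Li}).

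The lower bound in Main Result 3 follows the strategy of Skinner and E.~Urban \cite{SU} and of J.~Bella\"iche and G.~Chenevier \cite{BC1}; see also \cite{Wa}. For $n=1$, the representation we deform is the one used by V.~Hernandez \cite{He}. A single Selmer class would not suffice here. We obtain a three-step extension, which shows that a cyclotomic height pairing vanishes, and this replaces any appeal to a parity theorem. The upper bound is in the spirit of B.~Mazur and K.~Rubin \cite{MR}. It uses tame height pairings like those of \cite{MT}, and so needs no residual hypothesis.

\begin{rmk}
The finiteness in Main Result 1 is not effective. The restriction to imaginary quadratic fields is used in Proposition \ref{ext}, whose analogue over a CM field would require Leopoldt's conjecture.
\end{rmk}

\begin{rmk}
We use the endoscopic classification for unitary groups \cite{Mo,KMSW}, namely weak base change and the case of generic parameters. For the results on which the classification originally depended, see \cite{AGIKMS,HD}.
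\end{rmk}

\subsection{Structure of the paper}
Section \ref{background} collects known results. Section \ref{measures} constructs the theta measures and proves Main Result 2. Sections \ref{deform} and \ref{tame} prove the two halves of Main Result 3. Section \ref{final} deduces Main Result 1.

\subsection{Notation and conventions}
We regard $K$ as a subfield of $\C$. We write $c$ for complex conjugation and $\sigma^c=c\sigma c$ for $\sigma\in G_K$. Fix $\chi_0\in\mathfrak X$. For an automorphic character $\nu$ of the norm one torus $\rU(1)$, put
\[\nu_K(x)=\nu(x/\bar x),\qquad \pi_\nu=\pi\otimes(\nu\circ\det),\qquad \Pi_\nu=\Pi\otimes\chi_0^{-1}\nu_K.\]
The characters $\chi_0^{-1}\nu_K$ exhaust $\mathfrak X$. We call $\nu$ \emph{positive} if the exponents $\lambda_j$ of $\Pi_\nu$ are positive. Langlands parameters and infinitesimal characters for unitary groups are always twisted by $\chi_0^{-1}$, so that $\pi_\nu$ has the parameters of $\Pi_\nu$.

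The letter $\ell$ denotes a split prime $\ge5$. We identify $\C$ with $\overline\Q_\ell$, which determines a prime $\fl\mid\ell$ of $K$. Galois representations have coefficients in a sufficiently large finite extension $E$ of $\Q_\ell$. The cyclotomic character $\chi_\ell$ has Hodge--Tate weight $-1$. We put $U^*=U^\vee(1)$, and call $U$ \emph{self-dual} if $U^c\cong U^*$.

\section{Background and setup}\label{background}

\subsection{Galois representations}
The following combines \cite{Mo,KMSW}, \cite[Theorem 2.1.1]{BLGGT} and \cite{Ca}.

\begin{thm}\label{galois}
Let $\tau$ be a cuspidal representation of the unitary group of a Hermitian or skew-Hermitian $K$-space of dimension congruent to $n$ modulo $2$. Suppose that $\tau_\infty$ is a discrete series with infinitesimal character $(\lambda_j)$. Suppose also that $\tau$ has cuspidal base change, or that the $\lambda_j$ differ pairwise by at least $2$. Then $\tau$ is tempered everywhere, and there is a semisimple self-dual de Rham representation $\rho_\tau$ of $G_K$ with these properties.
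\begin{enumerate}
\item At every finite place, its Frobenius-semisimple Weil--Deligne representation is the parameter of $\tau$ twisted by $|\cdot|^{1/2}$. In particular it is pure of weight $-1$.
\item Its Hodge--Tate weights are $-\lambda_j-\half$ at $\fl$ and $\lambda_j-\half$ at $\flb$.
\end{enumerate}
\end{thm}

We write $\rho_\nu$ for the representation attached to $\pi_\nu$. We also use that the local Langlands correspondence respects parabolic induction: the infinitesimal parameter of an irreducible subquotient of an induced representation is that of the inducing representation. For unitary groups, see \cite[\S2]{Pe}.

\subsection{Theta lifts}
Let $W$ be a skew-Hermitian $K$-space of dimension $n$ or $n+2$. Fix an additive character, and use $\chi_0$ for both splittings. We obtain a Weil representation $\omega$ of $G(\bA)\times\rU(W)(\bA)$, with theta functional $\Theta$. The lift $\theta_W(\pi_\nu)$ is spanned by the functions
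\[h\longmapsto\int_{G(\Q)\backslash G(\bA)}\Theta(\omega(g,h)\phi)\,\overline{f(g)}\,dg,\qquad\phi\in\omega,\ f\in\pi_\nu.\]

\begin{defn}
Let $\nu$ be positive. An $n$-dimensional space $W$ is \emph{adapted} to $\nu$ if it is definite, of the sign for which the Fock model is $\Sym(V\otimes_KW\otimes_K\C)$, and all local theta lifts of $\pi_\nu$ to $\rU(W)$ are nonzero.
\end{defn}

\begin{thm}\label{theta}
\leavevmode
\begin{enumerate}
\item If $\nu$ is positive and $\varepsilon(\half,\Pi_\nu)=1$, some $W$ is adapted to $\nu$. A space adapted to $\nu$ is adapted to every positive character that agrees with $\nu$ at the finite non-split places.
\item If $W$ is adapted to $\nu$ and $L(\half,\Pi_\nu)=0$, then $\theta_W(\pi_\nu)=0$.
\item Suppose that $W$ is adapted to $\nu$ and $\theta_W(\pi_\nu)=0$. Let $W'$ be the sum of $W$ and a hyperbolic plane. Then $\theta_{W'}(\pi_\nu)$ is cuspidal and nonzero.
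\item Let $J$ be an irreducible summand of the lift in (3). At each finite place, its parameter is the sum of that of $\Pi_\nu$ and $|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$. The component $J_\infty$ is holomorphic. Up to the twist by $\chi_0$, its lowest $\rU(n+1)\times\rU(1)$-type has highest weight
\[(a_1+\tfrac n2,\dots,a_n+\tfrac n2,\tfrac n2;\,-\tfrac n2),\qquad a_j=\lambda_j-n+j-\half.\]
\end{enumerate}
\end{thm}

Part (1) is theta dichotomy \cite{HKS,GI,Pa}; at split places every representation lifts \cite{Mi}. Parts (2) and (3) follow from the tower property and the Rallis inner product formula \cite{Ya}, \cite[\S11]{GQT}. In (3) the relevant value is $L(\frac32,\Pi_\nu)\ne0$, and the case $n=1$ is in the stable range. The difficulty at real places discussed in \cite{GQT} does not arise: $G(\R)$ is compact, so the archimedean integral computes a projection onto the $\pi_{\nu,\infty}$-isotypic part. Part (4) is \cite[Theorem 4.3]{AG} at non-split primes, \cite{Mi} at split primes, and \cite{KV} at infinity.

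\subsection{Selmer groups}\label{selmer}
Assume that $\Pi_\nu$ has $\lambda_n\ge\frac32$. Then neither $0$ nor $-1$ is a Hodge--Tate weight of $\rho_\nu$. Let $S$ be a sufficiently large finite $c$-stable set of finite places, containing $\fl$. Let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$. For a $G_S$-module $U$ put
\[C(U)=\operatorname{Cone}\Bigl(R\Gamma(G_S,U)\to\bigoplus_{v\in S,\,v\ne\fl}R\Gamma(K_v,U)\Bigr)[-1].\]
Define $C'(U)$ in the same way, with the single place $v=\fl$ in the sum. For representations over $E$, Poitou--Tate duality \cite[Chapters 5--6]{Ne} gives perfect pairings
\begin{equation}\label{PT}
H^iC(U)\times H^{3-i}C'(U^*)\longrightarrow E.
\end{equation}

Suppose that every irreducible constituent of $U$ occurs in $\rho_\nu$. By purity, $U$ and $U^*$ have no local cohomology at finite places $v\nmid\ell$. They have no invariants at $\fl$ or $\flb$. Hence
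\begin{align*}
\Sel(U)&:=H^1C(U)=\ker\bigl(H^1(G_S,U)\to H^1(K_\flb,U)\bigr),\\
\Sel'(U^*)&:=H^1C'(U^*)=\ker\bigl(H^1(G_S,U^*)\to H^1(K_\fl,U^*)\bigr),
\end{align*}
and these groups do not depend on $S$. The Euler characteristic formulas give
\begin{equation}\label{euler}
\dim\Sel(U)=\dim\Sel'(U^*).
\end{equation}

Let $A=E[t]/t^2$, with $G_K$ acting through $1+t\log\chi_\ell$. There is an exact sequence
\begin{equation}\label{bock}
0\to\Sel(U)\to\Sel(U\otimes A)\to\Sel(U)\xrightarrow{\ \log\chi_\ell\,\cup\ }H^2C(U).
\end{equation}

\section{Theta measures}\label{measures}

In this section $p\ge5$ is any split prime and $\fp$ is either prime above it. We identify $\C$ with $\C_p$ by an isomorphism inducing $\fp$. A \emph{measure} is a finite $\C_p$-linear combination of bounded measures with values in a finite extension of $\widehat{\Q_p^{\rm nr}}$. If the power series of such a measure on $\Z_p$ is nonzero, one of its coefficients has maximal absolute value. It then has finitely many zeros in the open unit disc, by Weierstrass preparation.

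\subsection{Taylor coefficients of theta functions}
Let $X$ be a definite skew-Hermitian $K$-space with Fock model $\Sym(X\otimes_K\C)$, and put $Y=\Hom_K(X,K)$. Write its Weil representation as $\omega_\infty\otimes\omega_p\otimes\omega^p$. Then $\omega_\infty$ consists of the polynomial functions on $Y\otimes_K\C$. Since $X_\fp$ is Lagrangian, $\omega_p$ consists of the Schwartz functions on $Y_\fp$, and $X_\fp$ acts through multiplication by characters. At both places $\rU(X)$ acts by linear substitution, times a character.

We normalize the Fock model so that, for $\phi\in\omega_p\otimes\omega^p$,
\[\vartheta_\phi(z)=\sum_{k\ge0}\frac{\Theta(z^k\otimes\phi)}{k!},\qquad z\in X\otimes_K\C,\]
is the usual reduced theta function. If $H$ is the associated positive Hermitian form, the action of $-\gamma\in X$ on $\phi$ corresponds to
\[(\mathsf T_\gamma\vartheta)(z)=\exp\bigl(-\pi H(z,\gamma)-\tfrac\pi2H(\gamma,\gamma)\bigr)\,\vartheta(z+\gamma).\]

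\begin{prop}\label{taylor}
There is $\Omega\in\C_p^\times$ with the following property. For each $\phi^p\in\omega^p$ and each lattice $L\subset Y_\fp$, there is a measure $\mu$ on $L$ such that
\[\Theta(P\otimes\phi_p\otimes\phi^p)=\Omega^{\deg P}\int_LP\,\phi_p\,d\mu\]
for all homogeneous $P\in\omega_\infty$ and all $\phi_p$ supported in $L$.
\end{prop}

\begin{proof}
We may enlarge $L$. The functional $\Theta$ is multiplicative in orthogonal sums. It therefore suffices to treat $\dim X=1$, provided that $\Omega$ does not depend on $X$ or $L$.

Choose an $\cO_K$-lattice $\Gamma\subset X$ that is self-dual at $p$, has $\Gamma_\fp$ dual to $L$, and is small enough away from $p$ to fix $1_L\otimes\phi^p$. Let $\vartheta$ be the theta function of this vector. The curve $\cE=(X\otimes_K\C)/\Gamma$ has a model over a number field with good ordinary reduction at our prime. The torsion of its formal group is $\cE[\fp^\infty]$.

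Let $\sigma$ be the reduced theta function of the divisor $(0)$, and let $\hat\sigma(t)$ be its expansion in the formal parameter. Suitably normalized, $\hat\sigma$ is $t$ times a unit power series with $p$-integral coefficients in a number field \cite[\S2]{BK}. We have $\vartheta=\sigma^dQ(\wp,\wp')$ for an even integer $d$ and a polynomial $Q$. Thus $\hat\vartheta(t)$ is a finite $\C_p$-linear combination of integral power series.

We recall why $\mathsf T_\gamma$ is given by formal translation; compare \cite[\S2]{BK}. Fix $r\ge1$. The operators $\mathsf T_\gamma$, formed with the Hermitian form of $\sigma$, define an action of $\Gamma_r=2\bar\fp^r\fp^{-r}\Gamma$. The function $\mathsf T_\gamma\sigma$ depends only on the image $x$ of $\gamma$ in $\cE[\fp^r]$. Consider the formal power series
\[u_x(z)=(\mathsf T_\gamma\sigma)(z)\big/\hat\sigma\bigl(t(z)\oplus t(x)\bigr).\]
For nonzero $\alpha\in\cO_K$, the square of $\sigma(\alpha z)/\sigma(z)^{\alpha\bar\alpha}$ is an elliptic function. For $\alpha\in\Z$ no square is needed. Translating this function by $x$, once analytically and once formally, gives
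\[u_{\alpha x}(\alpha z)=\pm u_x(z)^{\alpha\bar\alpha},\]
with sign $+$ when $\alpha\in\Z$. Take $\alpha\in\bar\fp$ with $\alpha\equiv1\bmod\fp^r$. Since $\alpha^j\ne\alpha\bar\alpha$ for all $j$, taking logarithms shows that $u_x$ is constant. Then $u_x^m=1$ for $m=2(\alpha\bar\alpha-1)$, so $u_{mx}=u_x^{m^2}=1$. As $m$ is prime to $p$, every $u_x$ equals $1$. It follows that $\mathsf T_\gamma\vartheta=\hat\vartheta(t\oplus t(x))$.

Let $e_p$ be our additive character of $\Q_p$. For $y\in L$, the character $x\mapsto e_p(y(x))$ of $\cE[\fp^\infty]$ comes from a homomorphism $\hat\cE\to\hat{\mathbb G}_m$. This homomorphism has the form $z\mapsto\exp(\Omega\,y(z))$. The constant $\Omega$ is independent of $y$ by linearity. It is independent of $X$ and $\Gamma$ because $K$-linear maps induce quasi-isogenies. A generator of $L$ gives an isomorphism of formal groups, so the Amice transform yields a measure $\mu$ with
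\[(\mathsf T_\gamma\vartheta)(z)=\int_L\exp(\Omega\,y(z))\,e_p(y(\gamma))\,d\mu(y)\qquad(r\geq1,\ \gamma\in\Gamma_r).\]
We fix the sign in the model of $\omega_p$ so that the left side is the theta function of $e_p(y(\gamma))1_L\otimes\phi^p$. These characters span the locally constant functions on $L$. Comparing Taylor coefficients proves the proposition.
\end{proof}

\subsection{Twisting by an unramified character}\label{twisting}
Let $\cK_1$ be the maximal compact subgroup of $\rU(1)(\bA_f)$. Let $h$ be any positive multiple of the index of $\rU(1)(\Q)\cK_1$, and put $w=h\cdot\#\cO_K^\times$. For $x\in\rU(1)(\bA)$, write $x_f^h\in\alpha\cK_1$ with $\alpha\in\rU(1)(\Q)$. Put $\beta(x)=\alpha^{\#\cO_K^\times}$, which does not depend on $\alpha$. The formulas
\[\psi(x)=x_\infty^w/\beta(x)\in\C^\times,\qquad\psi_\fp(x)=x_\fp^w/\beta(x)\in\Z_p^\times\]
define characters trivial on $\rU(1)(\Q)$ and at every finite non-split place. Note that $\psi$ does not depend on $p$. Replacing $h$ by a multiple replaces $\psi$ by a power.

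An \emph{arithmetic character} of $\Z_p^\times$ is one of the form $\kappa(t)=t^k\xi(t)$, with $k\ge0$ and $\xi$ of finite order. We attach to it the automorphic character $\nu_\kappa=\psi^k\cdot(\xi\circ\psi_\fp)$.

\begin{prop}\label{interp}
Let $W$ be adapted to $\nu$. There is a set $\mathfrak M$ of measures on $\Z_p^\times$ such that, for every arithmetic $\kappa$,
\[\theta_W(\pi_{\nu\nu_\kappa})=0\iff\int\kappa\,dm=0\ \text{ for all }m\in\mathfrak M.\]
\end{prop}

\begin{proof}
Take $X=V\otimes_KW$. Bases of $V$ and $W$ identify $Y$ with $M_n(K)$ and $G(\Q_p)$ with $\GL_n(\Q_p)$. Let $\omega^0$ be spanned by the vectors $P\otimes\phi_p\otimes\phi^p$ with $P$ in the $\pi_{\nu,\infty}$-isotypic part and $\phi_p$ supported in $\GL_n(\Z_p)$. It is stable under
\[G^0=G(\R)\times\GL_n(\Z_p)\times G(\bA_f^p).\]
Let $D_\kappa$ multiply $P$ by $\det^{wk}$ and $\phi_p$ by $\xi(\det^w)$. For $g\in G^0$ and $\phi\in\omega^0$,
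\[\omega(g)D_\kappa\phi=(\det g_\infty)^{wk}\,\xi(\det g_\fp)^w\,D_\kappa\omega(g)\phi
=\nu_\kappa(\det g)\,\kappa(\beta(\det g))\,D_\kappa\omega(g)\phi.\]

For $f\in\pi_\nu$ and $\phi\in\omega^0$, put
\[I_\kappa(\phi,f)=\int_{G(\Q)\backslash G(\bA)}\Theta(\omega(g)D_\kappa\phi)\,\overline{f(g)\nu_\kappa(\det g)}\,dg.\]
By weak approximation, a fundamental domain is a finite union of sets $g_iG(\R)\cK$, with $g_i\in G^0$ and $\cK$ a small compact open subgroup. Hence
\[I_\kappa(\phi,f)=\sum_i\kappa(\beta(\det g_i))\,\Theta(D_\kappa\phi_i),\qquad
\phi_i=\int_{g_iG(\R)\cK}\overline{f(g)}\,\omega(g)\phi\,dg\in\omega^0.\]
The $\phi_i$ do not depend on $\kappa$. By Proposition \ref{taylor}, there are measures $\mu_i$ on $\GL_n(\Z_p)$ with $\Theta(D_\kappa\phi_i)=\Omega^{nwk}\int\kappa(\det y)^w\,d\mu_i(y)$. Pushing forward and summing gives a measure $m_{\phi,f}$ with
\[I_\kappa(\phi,f)=\Omega^{nwk}\int_{\Z_p^\times}\kappa\,dm_{\phi,f}.\]
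Let $\mathfrak M$ be the set of all $m_{\phi,f}$. The implication $\Rightarrow$ is clear.

Conversely, suppose that all $I_\kappa(\phi,f)$ vanish, and put $\pi'=\pi_{\nu\nu_\kappa}$. By the Cauchy decomposition of polynomials on $M_n$, multiplication by $\det^{wk}$ maps the $\pi_{\nu,\infty}$-isotypic part onto the $\pi'_\infty$-isotypic part. Translating by $G(\Q_p)$, we see that the theta lift of $\pi'$ vanishes on all vectors whose component at $p$ is supported in $\GL_n(\Q_p)$.

If $\theta_W(\pi')\ne0$, project it onto an irreducible summand $\tau$. We obtain a nonzero equivariant map $\omega_p\to\pi'_p\otimes\tau_p$ that kills the functions supported in $\GL_n(\Q_p)$. By \cite{Mi}, the representation $\tau_p$ is determined by $\pi_p'$, and the map is unique up to a scalar. It is therefore given by the Godement--Jacquet integral at the center, which converges because $\pi'_p$ is tempered. That integral is nonzero on the characteristic function of a small compact open subgroup of $\GL_n(\Q_p)$. This is a contradiction.
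\end{proof}

\subsection{Changing the prime}
Let $\cZ(W,\psi)$ be the set of positive $\nu$ such that $W$ is adapted to $\nu$ and $\theta_W(\pi_{\nu\psi^k})=0$ for all $k\ge0$. No prime appears in this definition.

\begin{cor}\label{change}
The set $\cZ(W,\psi)$ is stable under multiplication by $\xi\circ\psi_\fq$, for every prime $\fq$ above a split prime $q\ge5$ and every finite order character $\xi$ of $\Z_q^\times$.
\end{cor}

\begin{proof}
Apply Proposition \ref{interp} at $\fq$ to $\nu\in\cZ(W,\psi)$. All moments of each $m\in\mathfrak M$ vanish. Polynomials are dense in the continuous functions on $\Z_q^\times$, so $m=0$. Now apply the proposition to the characters $t^k\xi(t)$.
\end{proof}

\section{Deformation of a cuspidal theta lift}\label{deform}

\subsection{A family of cusp forms}
The goal of this section is the following lower bound.

\begin{thm}\label{lower}
Let $W$ be adapted to $\nu$. Assume that $\lambda_n\ge\frac32$, and that $\pi_\nu$ and $\chi_0$ are unramified at $\ell$. If $\theta_W(\pi_\nu)=0$, then $\dim\Sel(\rho_\nu\otimes A)\ge2$.
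\end{thm}

Let $J$ be the cuspidal representation of $G'=\rU(W')$ given by Theorem \ref{theta}. We label the weight of a holomorphic form on $G'$ by its infinitesimal character $(\lambda_1,\dots,\lambda_{n+1};\lambda_{n+2})$, in which the first $n+1$ entries decrease. Holomorphic discrete series have $\lambda_{n+1}>\lambda_{n+2}$. Adding $(\frac{n-1}2,\dots,-\frac{n+1}2;\frac{n+1}2)$ to the weight in Theorem \ref{theta}(4) shows that $J$ has weight
\[\lambda^\circ=(\lambda_1,\dots,\lambda_n,-\half;\half).\]

Identify $G'(\Q_\ell)$ with $\GL_{n+2}(K_\fl)$. A \emph{refinement} of a representation of this group is an unramified character of the torus occurring in its normalized Jacquet module. We record it by its values $(x_1,\dots,x_{n+2})$ at $\ell$. In weight $\lambda$, the eigenvalues of the normalized Atkin--Lehner operators are the partial products of the numbers
\[z_j=x_j\ell^{\lambda_j}.\]
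Up to the twist by $\chi_0$, the representation $J_\ell$ is irreducibly induced from $\Pi_{\nu,\fl}$ and the trivial representation of $\GL_2$. It therefore has a refinement ending in $(\ell^{1/2},\ell^{-1/2})$. We fix such a refinement. It satisfies
\begin{equation}\label{ordinary}
z_{n+2}=1.
\end{equation}

Fix a neat tame level $\cK=\prod\cK_v$ at which $J$ has invariants, and put $\lambda(s)=\lambda^\circ+s(n+1,\dots,1;0)$. Since $\ell$ splits, the ordinary locus of the Shimura variety is dense. The construction of the cuspidal eigenvariety by Brasca \cite{Br}, which follows \cite{AIP} and includes a classicality theorem, supplies a closed disc around $s=0$ and a finite projective module $\cM$ over it with these properties.
\begin{itemize}
\item The tame Hecke algebra and the invertible operators $z_j$ act on $\cM$.
\item The fibre at $0$ contains the holomorphic forms in $J$ with the chosen level and refinement.
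\item For all large integers $s$ in the disc that are divisible by $\ell-1$, the fibre at $s$ consists of classical cusp forms of weight $\lambda(s)$.
\end{itemize}
(Here $\cM$ is a bounded slope part of the module of overconvergent cusp forms. The reference treats the similitude group. Forms on $G'$ are the direct summand cut out by a fibre of the similitude character.)

Let $\mathbb T$ be generated by the $z_j$ and the spherical operators at good split primes. Extend scalars to a smooth connected affinoid curve $\operatorname{Sp}B$, finite over the disc, on which the eigenvalues of $\mathbb T$ are defined. Then $\cM\otimes B$ has a Hecke-stable filtration with projective graded pieces, on each of which $\mathbb T$ acts by a character. Fix a point $x$ above $0$. Choose a graded piece $\cN$ such that $\cN_x$ has the Hecke module of $J$, with its refinement, as a subquotient. We freely pass to finite covers of $\operatorname{Sp}B$ and to connected affinoid neighborhoods of $x$. In particular, we assume that each $|z_j|$ is constant.

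The classical points with $s$ large form an infinite set $\cY$. For $y\in\cY$, Theorem \ref{galois} applies to the cuspidal representations contributing to $\cN_y$. They all have the same Galois representation $\rho_y$. The traces of the $\rho_y$ interpolate to a pseudocharacter over $B$ \cite[Proposition 7.1.1]{Ch}. After a finite cover, it is the trace of a continuous representation $\cR=\bigoplus\cR_i$ of $G_S$ on projective $B$-modules, with each $\cR_i$ generically absolutely irreducible \cite[\S7.8]{BC1}. Removing finitely many points from $\cY$, we have
\[\cR_y=\rho_y\quad(y\in\cY),\qquad\cR_x^{\rm ss}=\rho_\nu\oplus E\oplus E(1).\]
The last representation is multiplicity free, since its Hodge--Tate weights are distinct.

\subsection{Local properties of the family}

\begin{lem}\label{atl}
Over the fraction field of $B$, the restriction of $\cR$ to $G_{K_\fl}$ has a quotient character $\delta$, with values in $B^\times$, that specializes to $\chi_\ell$ at $x$. The restriction to $G_{K_\flb}$ has a subcharacter that specializes to $1$.
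\end{lem}

\begin{proof}
By \eqref{ordinary}, $|z_{n+2}|=1$. Let $\delta$ be $\chi_\ell$ times the unramified character sending geometric Frobenius to $z_{n+2}$. For $y\in\cY$, the representation $\rho_y$ is semistable at $\fl$. Its Hodge--Tate weights are $-\lambda_j(s)-\half$, and its Frobenius eigenvalues are $z_j(y)\ell^{-\lambda_j(s)-1/2}$. For large $s$, the last eigenvalue has strictly the largest valuation, and this valuation equals the largest Hodge--Tate weight. The sum of the other generalized eigenspaces is thus a weakly admissible submodule, and $\delta_y$ is a quotient of $\rho_y$.

Self-duality gives the subcharacter $(\delta_y^*)^c$ at $\flb$. The existence of an eigenvector with prescribed character, in $\cR$ or in its dual, is a Zariski closed condition. It holds on $\cY$, hence generically.
\end{proof}

Monodromy in families like ours is controlled by means of types in \cite{BC1} and, at non-split places of odd residue characteristic, by S.~Mundy \cite{Mu}. In our case a short argument covers all places.

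\begin{lem}\label{monodromy}
For $v\nmid\ell$, the monodromy operator of $\cR$ at $v$ has generically the same Jordan type as that of $\rho_\nu\oplus E\oplus E(1)$.
\end{lem}

\begin{proof}
Call these partitions $\mathbf d$ and $\mathbf d^\circ$. Ranks can only drop under specialization and semisimplification, so $\mathbf d$ dominates $\mathbf d^\circ$. For all but finitely many $y\in\cY$, the type of $\rho_y$ is $\mathbf d$. The function
\[Q(\mathbf d)=\tfrac1{12}\sum_i(d_i^3-d_i)\in\half\Z\]
is strictly increasing for the dominance order. If $\mathbf d\ne\mathbf d^\circ$, then $Q(\mathbf d)\ge Q(\mathbf d^\circ)+\half$.

We work with $G'$ at the rational prime below $v$, and keep the subscript $v$. For almost all $y\in\cY$, the representations contributing to $\cN_y$ are summands of representations $\Ind\tau$, where $\tau$ is a discrete series of a Levi subgroup whose parameter has type $\mathbf d$. As the level is fixed, only finitely many $\tau$ occur up to unramified twist. Let $I$ be the sum of the $\cK_v$-invariants in the algebraic families $\Ind(\tau\otimes\alpha)$, where $\alpha$ runs over unramified characters. This module is finitely generated over the Bernstein center.

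The annihilator of $I$ in the Hecke algebra kills $\cN_y$ for infinitely many $y$. It therefore kills $\cN$, and hence $J_v^{\cK_v}$. The quotient of the Hecke algebra by this annihilator embeds in a finite power of $I$. So $J_v^{\cK_v}$ is a subquotient of $I$ and, by the Artin--Rees lemma, of one of its fibres. Thus $J_v$ is a subquotient of some $\Ind(\tau\otimes\alpha)$.

Now compare infinitesimal parameters. Write the absolute values of the Frobenius eigenvalues as $q_v^{e_i}$, and consider $\sum e_i^2$. For $J_v$ this sum is $Q(\mathbf d^\circ)+\half$, by Theorem \ref{theta}(4). For $\tau\otimes\alpha$ it is at least $Q(\mathbf d)$, with equality only if $\alpha$ is unitary. So if $\mathbf d\ne\mathbf d^\circ$, then $\alpha$ is unitary and $J_v$ is tempered. This contradicts Theorem \ref{theta}(4).
\end{proof}

\subsection{A three-step extension}

\begin{prop}\label{ext}
There is a representation $M$ of $G_S$ with socle $E(1)$ and cosocle $E$ such that:
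\begin{enumerate}
\item the surjection $M\to E$ splits at every finite place other than $\fl$;
\item the injection $E(1)\to M$ splits at $\fl$;
\item the middle piece $M^\circ=\ker(M\to E)/E(1)$ is nonzero, and its semisimplification is a summand of $\rho_\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cR_1$ be the summand whose fibre at $x$ contains $E$, and let $d$ be its rank. On $\cY$, purity shows that the Hodge--Tate weights of $\det\cR_1$ at $\fl$ and $\flb$ sum to $-d$. The same holds at $x$ by analyticity. There each constituent of $\rho_\nu$ contributes minus its dimension, and $E$ contributes $0$. So $E(1)$ also occurs in the fibre of $\cR_1$.

By Ribet's lemma \cite[\S1.7]{BC1}, $\cR_1$ has a lattice over the completed local ring at $x$ whose reduction $\tilde M$ has cosocle $E$. Let $M$ be the quotient of $\tilde M$ by the largest submodule not having $E(1)$ as a constituent. Its socle is $E(1)$.

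By Lemma \ref{atl}, the fibre of some summand $\cR_i$, for any lattice, has an invariant vector at $\flb$. The only constituent with Hodge--Tate weight $0$ there is $E$. So $i=1$, and the vector maps nontrivially to $E$. This proves (1) at $\flb$. In the same way, $\tilde M$ has a $G_{K_\fl}$-equivariant surjection onto $E(1)$. Only $E(1)$ has Hodge--Tate weight $-1$, so this map factors through $M$ and is nonzero on its socle. This proves (2).

Let $v\nmid\ell$. Since $M^\circ$ and $(M^\circ)^*$ have no local cohomology, $M$ is locally the direct sum of $M^\circ$ and an extension of $E$ by $E(1)$. The rank of monodromy is superadditive in exact sequences. By Lemma \ref{monodromy}, its rank on $M$ therefore equals the sum of its ranks on the constituents. Hence the extension of $E$ by $E(1)$ has trivial monodromy, and so it splits. This completes (1).

Suppose that $M^\circ=0$. By (1) and Kummer theory, $M$ is then a nonzero class in $\cO_K[1/\fl]^\times\otimes E$ that vanishes at $\flb$. This space is spanned by a generator of a power of $\fl$, whose $\flb$-adic logarithm is nonzero. The contradiction proves (3).
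\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Suppose that $\dim\Sel(\rho_\nu\otimes A)\le1$. Then $\dim\Sel(\rho_\nu)\le1$ by \eqref{bock}. For every irreducible quotient $U$ of $M^\circ$, the corresponding quotient of $M$ gives a nonzero class in $\Sel(U)$. For every irreducible submodule $U$, the corresponding submodule of $M$ gives a nonzero class in $\Sel'(U^*)$. By \eqref{euler}, all these $U$ are the same constituent. It occurs only once, so $M^\circ=U$. We obtain generators $a$ of $\Sel(U)$ and $b$ of $\Sel'(U^*)$.

Let $M_1=\ker(M\to E)$. By Proposition \ref{ext}(1), the class of $M$ in $H^1(G_S,M_1)$ lifts to a class $[M]\in H^1C(M_1)$, which maps to $a$. The class $b$ dies in $H^1(G_S,M_1^*)$. Its image in $H^1C'(M_1^*)$ is thus the boundary of some
\[r\in H^0(K_\fl,M_1^*)=\Hom_{G_{K_\fl}}(M_1,E(1)).\]
By functoriality of \eqref{PT},
\[\langle\log\chi_\ell\cup a,\,b\rangle=\pm\inv_\fl\bigl(\log\chi_\ell\cup r_*[M]\bigr).\]
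The space containing $r$ is one-dimensional, so $r$ extends to $M$ by Proposition \ref{ext}(2). Hence $r_*[M]=0$ in $H^1(K_\fl,E(1))$. Since $b$ spans $\Sel'(U^*)$, we get $\log\chi_\ell\cup a=0$. Now \eqref{bock} gives $\dim\Sel(U\otimes A)=2$, a contradiction.
\end{proof}

\section{Selmer groups of tame twists}\label{tame}

\subsection{Self-dual constituents}
We do not assume that $\rho_\nu$ is irreducible. The following weaker statement suffices. Its proof compares formal characters in compatible systems, as in \cite{FW} and the works cited there.

\begin{lem}\label{one}
For $\ell$ outside a set of Dirichlet density zero, $\rho_\nu$ has at most one self-dual irreducible constituent.
\end{lem}

\begin{proof}
Outside a set of density zero, every irreducible constituent is crystalline in the Fontaine--Laffaille range and is residually irreducible over $K(\mu_\ell)$ \cite[Proposition 5.3.2]{BLGGT}. A self-dual constituent is totally odd by \cite{BC2}. For large $\ell$ it therefore belongs to a compatible system \cite[Theorem 5.5.1]{BLGGT}.

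Suppose that there are two such constituents. By \cite[Theorem 1.7]{PT}, some member $\rho'$ of the compatible system of $\rho_\nu$ is irreducible. Let $U_1,U_2$ be the members of the two other systems at the same prime. Let $\mathbf G$ be the Zariski closure of the image of $G_K$ in $\rho'\oplus U_1\oplus U_2$. The characteristic polynomial on $U_1\oplus U_2$ divides that on $\rho'$ at Frobenius elements, and hence on all of $\mathbf G$. So the weights of a maximal torus on $U_1\oplus U_2$ occur, with multiplicity, in $\rho'$. The weights of $\rho'$ have multiplicity one, because its Hodge--Tate weights are distinct.

Each class of weights modulo the root lattice has a unique minimal dominant member. This member occurs in every representation that has a weight in the class. Let $\Sigma$ be the set of minimal dominant weights occurring in $\rho'$. Each $\mathbf G^\circ$-constituent contributes exactly one. By Clifford's theorem, the normalizer in $\mathbf G$ of the Borel pair permutes $\Sigma$ transitively. Each $U_i$ shares a weight with $\rho'$, so it contains one element of $\Sigma$, and hence all of them. Thus $U_1$ and $U_2$ share a weight, a contradiction.
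\end{proof}

\subsection{A symmetry forced by minimality}

\begin{thm}\label{upper}
Assume that $\lambda_n\ge\frac32$ and that $\rho_\nu$ has at most one self-dual irreducible constituent. There is a finite product $\nu'$ of finite order characters $\xi\circ\psi_\fq$, with $\fq$ above split primes $q\ge5$ other than $\ell$, such that
\[\dim\Sel(\rho_{\nu\nu'}\otimes A)\le1.\]
\end{thm}

We begin with a preliminary twist. Choose an odd prime $r\nmid\ell w$ and a split prime $q_0\equiv1\bmod r$ away from $S$. Twist by $\xi_0\circ\psi_{\fq_0}$, with $\xi_0$ of order $r$. There is then an element $g_0$ of a pro-$r$ subgroup of inertia at $\fq_0$ such that
\begin{equation}\label{scalar}
g_0\text{ acts as a scalar }\zeta\text{ of order }r,\qquad g_0^c\text{ acts as }\zeta^{-1}.
\end{equation}
This persists under further twists of the allowed kind with $q\ne q_0$. Among those twists choose one, $\rho$, that minimizes $\dim\Sel(U)$ for
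\[U=\rho\oplus(\rho\otimes A).\]
Enlarge $S$ accordingly. Let $H\subset G_S$ be the subgroup acting trivially on $U$, $U^c$ and $E(1)$. The element $g_0$ is central in $G_S/H$ and acts on $U$ and $U^*$ by nontrivial scalars. So classes in $H^1(G_S,U)$ and $H^1(G_S,U^*)$ are determined by their restrictions to $H$, which are equivariant homomorphisms.

\begin{prop}\label{symmetry}
For all $a\in\Sel(U)$ and $b\in\Sel'(U^*)$,
\[\langle b(\sigma^c),a(\tau)\rangle=\langle b(\tau^c),a(\sigma)\rangle\qquad(\sigma,\tau\in H).\]
\end{prop}

\begin{proof}
\emph{Step 1: a mixed extension.} The class $b\cup a\in H^2(G_S,E(1))$ is locally trivial, hence zero. Write $\varrho$ for the action on $U$. Choose cocycles, and put $b'(\sigma)=b(\sigma)\circ\varrho(\sigma)$. There is then a continuous function $e$ such that
\[\mathbf m=\begin{pmatrix}\chi_\ell&b'&e\\0&\varrho&a\\0&0&1\end{pmatrix}\]
is a representation of $G_S$. Where $1-\varrho(g)$ is invertible, put
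\[\Phi(g)=e(g)+b'(g)(1-\varrho(g))^{-1}a(g).\]
Let $\cO=\cO_E$, and let $T\subset U$ be a stable lattice. Let $\Delta$ generate the Fitting ideal of the torsion of $H^2C(T)$. After scaling $a$, $b$ and $e$, we may assume three things: $\mathbf m$ is integral, $b$ is an integral coboundary at $\fl$, and $a$ comes from $\Delta\cdot H^1C(T)$.

Let $L$ be obtained from $K(\mu_{\ell^\infty})$ by adjoining all $\ell$-power roots of $S$-units. Let $g\in G_S$ fix $L$ and satisfy \eqref{scalar} on $U$. In Steps 2--4 we prove that
\begin{equation}\label{phi}
\Phi(g)+\Phi(g^c)=0.
\end{equation}

\emph{Step 2: an auxiliary prime.} Fix $m\ge1$. By Chebotarev, there is a prime $\fq\notin S$, above a split prime $q\ge5$, with a Frobenius element $F$ as close to $g$ as we wish. In particular, $q\equiv1\bmod\ell^m$, and all $S$-units are $\ell^m$-th powers modulo $\fq$. Compose $x\mapsto\psi_\fq(x/\bar x)$ with a surjection $\Z_q^\times\to\Z/\ell^m$. Class field theory turns this into a homomorphism $u:G_K\to\Z/\ell^m$, unramified outside $q$. It has the following properties.
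\begin{itemize}
\item $u(\sigma^c)=-u(\sigma)$.
\item The image of inertia at $\fq$ is generated by $w$.
\item $u$ vanishes on the decomposition groups at $v\in S$. Indeed, for $x\in K_v^\times$ the element $\psi_\fq(x/\bar x)=\beta(x/\bar x)^{-1}$ is an $S$-unit.
\end{itemize}
Since $1-\zeta\in\cO^\times$, the modules $T$ and $T^*$ have no local cohomology at $\fq$ or $\bar\fq$. We add these two places when forming $C$. This does not change $C(T)$ or $\Delta$.

\emph{Step 3: $a$ deforms along $u$.} Let $R=\cO[\Z/\ell^m]$, with Galois action through $u$. Represent $C(T\otimes R)$ by a bounded complex $(P^\bullet,d)$ of finite free $R$-modules. Its specialization at a character $\xi$ of $\Z/\ell^m$ has $H^0=0$ and $H^1=\Sel(U\otimes(\xi\circ u))$. By minimality, the rank of $d^1$ at any $\xi$ is at most its rank $s$ at the trivial character. Thus all minors of $d^1$ of size $s+1$ vanish in $R$.

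Choose bases in which $d^1$ is in Smith normal form modulo the augmentation ideal. Write its first $s$ rows as $(D_1\ D_2)$, with $D_1$ square. Modulo the augmentation ideal, $D_2=0$ and $\det D_1$ is a unit times $\Delta$. A $1$-cocycle of $P^\bullet\otimes_R\cO$ has the form $(0,z)$. The vanishing of the minors shows that
\[\bigl(-\operatorname{adj}(D_1)D_2z,\ \det(D_1)z\bigr)\]
is a cocycle of $P^\bullet$. Hence every element of $\Delta\cdot H^1C(T)$ lifts to $H^1C(T\otimes R)$.

Now map $R$ to $(\cO/\ell^m)[X]/X^2$ by sending the generator to $1+X$. We obtain a cocycle $a+Xa_1$ for $\varrho\cdot(1+Xu)$. It is a coboundary at all $v\in S$ other than $\fl$.

\emph{Step 4: reciprocity.} Regard $(e,a+Xa_1)$ as a cochain for the upper left $2\times2$ block of $\mathbf m$, twisted by $1+Xu$. Its coboundary is $(X\mathbf z,0)$, where
\[\mathbf z(\sigma,\tau)=b'(\sigma)a_1(\tau)+u(\sigma)\bigl(\chi_\ell(\sigma)e(\tau)+b'(\sigma)a(\tau)\bigr).\]
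So $\mathbf z$ is a global $2$-cocycle in $(\cO/\ell^m)(1)$, and its local invariants sum to zero. At $v\in S$ we have $\mathbf z=b\cup a_1$, and one of the two factors is a coboundary. Only $\fq$ and $\bar\fq$ can contribute.

The class of $\mathbf z$ is unchanged when $\mathbf m$ is conjugated by an integral unipotent block matrix and $a_1$ is adjusted accordingly. At $\fq$, such a conjugation makes $a$ and $b'$ vanish on the decomposition group. It turns $e$ into the unramified cocycle with value $\Phi(F)$ at $F$, and $\mathbf z$ into $u\cup e$. Fix a primitive $\ell^m$-th root of unity. Let $i_\fq$ be an element of inertia that multiplies the $\ell^m$-th roots of a uniformizer by it. The formula for the tame symbol gives
\[\inv_\fq\mathbf z=\pm u(i_\fq)\Phi(F),\]
with a sign that is the same at every place. At $\bar\fq$ we may use $F^c$ and $i_{\bar\fq}=(i_\fq^c)^{-1}$, because $c$ inverts roots of unity. Thus $u(i_{\bar\fq})=u(i_\fq)$, and
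\[w\,\bigl(\Phi(F)+\Phi(F^c)\bigr)\equiv0\pmod{\ell^m}.\]
Letting $m\to\infty$ and $F\to g$ proves \eqref{phi}.

\emph{Step 5: commutators.} The element $g_0$ fixes $\mu_{\ell^\infty}$ and lies in a pro-$r$ group, so it fixes $L$. For $\sigma,\tau\in H$, the commutator $[\sigma,\tau]$ also fixes $L$. The matrix $\mathbf m([\sigma,\tau])$ differs from the identity only in the corner, where its entry is $b(\sigma)a(\tau)-b(\tau)a(\sigma)$. Applying \eqref{phi} to $[\sigma,\tau]g_0$ and to $g_0$ gives
\[b(\sigma)a(\tau)-b(\tau)a(\sigma)+b(\sigma^c)a(\tau^c)-b(\tau^c)a(\sigma^c)=0.\]
Replacing $\sigma$ by $g_0\sigma g_0^{-1}$ multiplies the four terms by $\zeta^{-1},\zeta,\zeta,\zeta^{-1}$. Since $\zeta\ne\zeta^{-1}$, the two middle terms cancel. Replacing $\tau$ by $\tau^c$ gives the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{upper}}
Let $U_0$ be an irreducible constituent of $\rho$ with $\Sel(U_0)\ne0$. By \eqref{euler} we may fix a nonzero $b\in\Sel'(U_0^*)$. Let $a\in\Sel(U_0)$ be nonzero. Then $a(H)$ spans $U_0$, and $b(H)$ spans $U_0^*$. By Proposition \ref{symmetry}, every linear relation among the $a(\sigma)$ also holds among the $b(\sigma^c)$. So there is an isomorphism $j:U_0\to U_0^*$ with
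\[j\,a(\sigma)=b(\sigma^c)\quad(\sigma\in H),\qquad j(\gamma x)=\gamma^cj(x)\quad(\gamma\in G_S).\]
The form $\langle jx,y\rangle$ is symmetric, again by the proposition. Thus $U_0$ is self-dual. By Schur's lemma $j$ is unique up to a scalar, so $b$ determines $a$ up to a scalar. Our twists do not change which constituents are self-dual. Hence $\dim\Sel(\rho)\le1$.

By \eqref{bock}, it remains to show that $a$ does not lift to a class $\tilde a\in\Sel(U_0\otimes A)$. Suppose that it does. The extension $U_0\otimes A$ of $U_0$ by itself is non-split, since its class $\log\chi_\ell\cdot\mathrm{id}$ has nonzero trace. So $\tilde a(H)$ spans $U_0\otimes A$.

The representation $A=A^c$ carries an invariant non-degenerate alternating form. Tensoring it with $j$ gives an isomorphism $\tilde\jmath:U_0\otimes A\to(U_0\otimes A)^*$ with the same equivariance as $j$, for which $\langle\tilde\jmath x,y\rangle$ is alternating. The cocycle $\tilde b(\sigma)=\tilde\jmath\,\tilde a(\sigma^c)$ defines a class in $\Sel'((U_0\otimes A)^*)$, because $c$ exchanges $\fl$ and $\flb$. Proposition \ref{symmetry}, applied to $\tilde a$ and $\tilde b$, shows that $\langle\tilde\jmath x,y\rangle$ is also symmetric. This contradicts non-degeneracy. \qed

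\section{Main results on non-vanishing}\label{final}

\subsection{Theta lifts and central values}

\begin{thm}\label{lifts}
Let $W$ be adapted to $\nu$, and let $p\ge5$ be split. For all but finitely many arithmetic characters $\kappa$ of $\Z_p^\times$,
\[\theta_W(\pi_{\nu\nu_\kappa})\ne0\qquad\text{and}\qquad L(\half,\Pi_{\nu\nu_\kappa})\ne0.\]
\end{thm}

\begin{proof}
We first show that $\cZ(W,\psi)$ is empty, for every choice of $h$ in Section \ref{twisting}. Suppose that it contains $\nu_1$. Multiplying by $\psi$, we may assume that $\lambda_n\ge\frac32$. By Lemma \ref{one}, choose a split prime $\ell\geq 5$ at which $\pi_{\nu_1}$ and $\chi_0$ are unramified and $\rho_{\nu_1}$ has at most one self-dual constituent. Theorem \ref{upper} gives a character $\nu'$, unramified at $\ell$, with $\dim\Sel(\rho_{\nu_1\nu'}\otimes A)\le1$. By Corollary \ref{change}, $\nu_1\nu'$ still lies in $\cZ(W,\psi)$. So $\theta_W(\pi_{\nu_1\nu'})=0$, which contradicts Theorem \ref{lower}.

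Now suppose that $\theta_W(\pi_{\nu\nu_\kappa})=0$ for infinitely many $\kappa$. Infinitely many of these $\kappa$ agree on $\mu_{p-1}$ with $t^{k_0}$, for some $k_0\ge0$. Every measure in Proposition \ref{interp} then has infinitely many zeros on this branch, so it vanishes on the branch. The same proposition gives $\theta_W(\pi_{\nu\psi^k})=0$ for all $k\ge0$ with $k\equiv k_0\bmod(p-1)$. Thus $\nu\psi^{k_0}\in\cZ(W,\psi^{p-1})$, which is impossible. The statement on $L$-values follows from Theorem \ref{theta}(2).
\end{proof}

\begin{thm}\label{main}
Let $\pi$ be an automorphic representation of the unitary group of a definite Hermitian $K$-space, with cuspidal base change $\Pi$. Let $D\ge1$, and let $p\ge5$ split in $K$. For all but finitely many definite $\chi\in\mathfrak X$ of conductor dividing $Dp^\infty$,
\[L(\half,\Pi\otimes\chi)\ne0\iff\varepsilon(\half,\Pi\otimes\chi)=1.\]
\end{thm}

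\begin{proof}
The implication $\Rightarrow$ is the functional equation. Conjugating the embedding $K\subset\C$ negates the $\lambda_j$, so it suffices to treat positive $\nu$. The characters $\nu$ in question are trivial on a fixed open subgroup of the prime-to-$p$ part of $\cK_1$. Such a character is determined up to finitely many possibilities by its infinity type and its restriction to $\Z_p^\times$. These characters therefore fall into finitely many cosets of the group $\{\psi^k\cdot(\xi\circ\psi_\fp):k\in\Z\}$.

The positive members of a coset are the characters $\nu\nu_\kappa$, where $\nu$ is a positive member of smallest infinity type. Suppose that one of them has root number $1$. By Theorem \ref{theta}(1), a single space $W$ is then adapted to all of them. Theorem \ref{lifts} completes the proof.
\end{proof}

\subsection{Applications}\label{appl}

\begin{cor}
Let $\nu$ be positive with $\varepsilon(\half,\Pi_\nu)=1$, and let $p\ge5$ be split. Let $\mathcal L$ be an analytic function on a component of the character space of $\Z_p^\times$. Suppose that $\mathcal L(\kappa)$ is a nonzero multiple of $L(\half,\Pi_{\nu\nu_\kappa})$ for infinitely many arithmetic $\kappa$. Then $\mathcal L\ne0$.
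\end{cor}

This follows at once from Theorems \ref{theta}(1) and \ref{lifts}. It applies to the $p$-adic $L$-function of \cite{EHLS} for a definite group, whenever that function is defined, after specializing to $\pi$ and restricting to the anticyclotomic line. The modified Euler factors at $p$ are nonzero at the center because $\Pi$ is tempered.

\begin{cor}\label{gln}
Let $\Pi$ be a regular algebraic conjugate self-dual cuspidal representation of $\GL_n(\bA_K)$. If $n\equiv2\bmod4$, assume that $\Pi$ is square-integrable at some finite non-split place. Then the conclusion of Theorem \ref{main} holds for $\Pi$.
\end{cor}

\begin{proof}
If $n\not\equiv2\bmod4$, there is a definite unitary group in $n$ variables that is quasi-split at all finite places. Otherwise there is one that is quasi-split at all finite places except the given one. In both cases every local packet attached to $\Pi$ is nonempty. Since $\Pi$ is cuspidal, the multiplicity formula \cite{Mo,KMSW} shows that $\Pi$ is a base change from this group.
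\end{proof}

\begin{cor}
Let $f$ be a newform of weight at least $2$, with trivial character and without complex multiplication. Let $m\ge1$. If $m\equiv1\bmod4$, assume that some prime exactly dividing the level of $f$ does not split in $K$. Consider the Hecke characters $\chi$ of $K$ that have bounded conductor and restrict to $\eta^{m+1}$. Then $L(\half,\Sym^mf_{/K}\otimes\chi)\ne0$ for all but finitely many such $\chi$ with root number $+1$.
\end{cor}

\begin{proof}
The symmetric power is automorphic by \cite{NT}. Its base change to $K$ is cuspidal because $f$ has no complex multiplication. It is a twist of the Steinberg representation above each prime exactly dividing the level. Apply Corollary \ref{gln} with $n=m+1$.
\end{proof}

\end{document}
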